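\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\def\poly{\operatorname{poly}}
\def\polylog{\operatorname{polylog}}
\def\base{\operatorname{base}}
\def\score{\operatorname{score}}
\def\KK{\mathbb{K}}
\def\NL{\mathrm{NL}}
\def\NC{\mathrm{NC}}
\def\SAC{\mathrm{SAC}}
\def\LOGCFL{\mathrm{LOGCFL}}
\def\Opt{\mathsf{Opt}}
\def\Visit{\mathsf{Visit}}
\def\Main{\mathsf{Main}}

\begin{document}
\title{Constant-Round Doubly-Efficient Interactive Proofs for Nondeterministic Logspace and LOGCFL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An interactive proof is doubly efficient if the honest prover runs in polynomial time and the verifier in almost linear time. Goldwasser, Kalai and Rothblum \cite{GKR} constructed such proofs for all of logspace-uniform $\NC$, using polylogarithmically many rounds.

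Reingold, Rothblum and Rothblum \cite{RRR} showed that a constant number of rounds is enough for deterministic computations in polynomial time and space $n^\delta$. Nondeterministic logspace is not known to be of this kind, and whether $\NL$ has doubly-efficient proofs with a constant number of rounds remained open.

We show that it does. For every $\epsilon>0$, every language in $\LOGCFL\supseteq\NL$ has a public-coin interactive proof with $O(1)$ rounds, $O(n^\epsilon)$ bits of communication, a polynomial-time prover and an $\widetilde O(n)$-time verifier. Soundness is unconditional. We also obtain constant-round streaming interactive proofs with space and communication $O(n^\epsilon)$ for the same languages, including directed reachability.
\end{abstract}

\section{Introduction}
Goldwasser, Kalai and Rothblum \cite{GKR} initiated the study of interactive proofs that a real server could give to a weak client. The prover must run in polynomial time and the verifier in almost linear time. A false claim must still be rejected whatever the power of the party making it. The number of rounds is a basic cost of such a protocol, and one would like to know which computations can be verified with a constant number.

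There are two general methods. The first follows a circuit layer by layer and pays in rounds for every layer. The second, due to Reingold, Rothblum and Rothblum \cite{RRR}, cuts a small-space computation into segments and verifies the segments as a batch. It needs only a constant number of rounds, but it depends on every true statement having a unique proof.

The class $\NL$ falls between the two. A language in $\NL$ asks for reachability in a directed graph on $n^c$ vertices, which is too large for the verifier to search or even to write down. The known circuits for this problem have at least logarithmic depth. A path is a natural proof, but it is far from unique. The same difficulties arise for the larger class $\LOGCFL$ of languages that reduce to a context-free language in logarithmic space. In this paper we give constant-round doubly-efficient proofs for all of $\LOGCFL$.

\subsection{Previous Work}
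The protocol of \cite{GKR} uses $O(d\log n)$ rounds for logspace-uniform circuits of depth $d$ and polynomial size. Applied to repeated squaring of the adjacency matrix, with sum-checks over an alphabet of size $n^\epsilon$, its method gives $O(\log n)$ rounds for $\NL$. To our knowledge no better bound was known. We will use the main theorem of \cite{RRR} in the following form.

\begin{fact}[\cite{RRR}]\label{fact:rrr}
There is an absolute constant $C$ such that the following holds for every constant $\delta>0$. Every language decidable deterministically in time $\poly(n)$ and space $S\geq\log n$ has a public-coin interactive proof with $O(1)$ rounds, perfect completeness and soundness error $1/2$. The communication is $O(S^Cn^\delta)$, the prover runs in time $\poly(n)$, and the verifier runs in time $\widetilde O(n)+O(S^Cn^\delta)$.
\end{fact}

Fact~\ref{fact:rrr} would cover $\NL$ if directed reachability had a polynomial-time algorithm with space $n^\delta$. The best known space bound for such an algorithm, on graphs with $N$ vertices, is $N/2^{\Theta(\sqrt{\log N})}$ \cite{BBRS}.

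Goldreich and Rothblum \cite{GR} gave constant-round proofs with better trade-offs for uniform $\mathrm{AC}^0[2]$ and $\NC^1$. Amit and Rothblum \cite{AR} gave constant-round protocols for logspace-uniform circuits of bounded depth. Their protocols assume one-way functions and are sound only against efficient provers, and they point out that unconditional constant-round proofs are not known for $\NC$. Recent work extends \cite{RRR} to longer computations \cite{BGHK,CHKX} and gives non-interactive proofs for them \cite{WX}, again for deterministic machines. In the streaming model, Cormode, Thaler and Yi \cite{CTY} obtain polylogarithmic cost for all of $\NC$ with polylogarithmically many rounds.

\subsection{Previous Results and Our Techniques}
We first explain why the method of \cite{RRR} does not handle nondeterminism. To verify many segments together, the verifier asks for short checksums of their proofs. If each true segment has only one proof, a prover who tampers with a checksum has to lie about many segments, and a random sample catches him. If true segments have many proofs, he can meet the checksums by switching among valid proofs, and keep his lie in one place.

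So we need a machine with at most one path between \emph{any} two configurations. This is strong unambiguity in the sense of \cite{BJLR}. Reinhardt and Allender \cite{RA} made $\NL$ unambiguous in a weaker sense, by combining random weights with inductive counting \cite{Imm,Sze}. Their machine knows the sum of all distances from the source. It guesses a path to each vertex and compares the total weight with that sum. The whole computation is unique, but a piece of it is not, because the prover can announce a partial sum that leaves room for longer paths.

Our main technical point is a replacement for this running sum. Suppose that each of polynomially many items has a set of short certificates, that certificates have small integer scores, and that the best certificate of each item is unique. Suppose also that we know the histogram of the best scores. We combine certificates into trees of constant arity, and at every node a hash function decides whether the combination survives. Higher scores make survival more likely. The histogram lets us tune the survival rate so that the population stays constant from level to level. This has two consequences.
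\begin{itemize}
\item If even one best certificate is withheld, the population is slightly too small. The deficit is amplified at each level until nothing survives. So every tree that reaches the top contains all the best certificates.
\item No surviving tree, at any level, has much score to spare. So it can contain only a few inferior certificates, and there are few surviving trees altogether. A short fingerprint then identifies each of them.
\end{itemize}
The label of the root is thus a short commitment to all the best certificates, and each subtree can be opened in only one way. We use one commitment for each layer of a circuit, and compute the histogram of each layer from the commitment to the layer below.

Several ingredients come from earlier work. Inductive counting for $\LOGCFL$ is due to Borodin et al.~\cite{BCDRT}, isolation of proof trees to G\'al and Wigderson \cite{GW}, and the use of fresh weights in each layer to van Melkebeek and Prakriya \cite{vMP}. Hashing a power of a set to prove that the set is large goes back to Goldwasser and Sipser \cite{GS}. Repeatedly merging and filtering lists is the pattern of Wagner's algorithm \cite{Wag}, and hashing to pass from few paths to unique paths appears in \cite{GSTV}. The protocol for strongly unambiguous computations in Appendix~\ref{app} is an adaptation of \cite{RRR,RRR18}. Table~\ref{table} compares the results.

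\begin{table}[ht]
\centering
\begin{tabular}{l l c l}
\hline\hline
Paper & Class & Rounds & Soundness\\
\hline
\cite{GKR} & logspace-uniform $\NC$ & $\polylog n$ & unconditional\\
\cite{AR} & logspace-uniform $\NC$ & $O(1)$ & computational\\
\cite{GR} & uniform $\mathrm{AC}^0[2]$ and $\NC^1$ & $O(1)$ & unconditional\\
\cite{RRR} & deterministic, time $\poly(n)$, space $n^\delta$ & $O(1)$ & unconditional\\
This work & $\NL$ and $\LOGCFL$ & $O(1)$ & unconditional\\
\hline
\end{tabular}
\caption{Protocols with a polynomial-time prover and an almost linear-time verifier.}
\label{table}
\end{table}

\section{Preliminaries}
Throughout, $n$ is the input length and is sufficiently large, logarithms are to base $2$, and $\delta>0$ is a small constant. The constants in the exponents of $n^{O(\delta)}$ and $S^{O(1)}$ are \emph{absolute}. All other hidden constants, including the degree of $\poly(n)$, may depend on $\delta$ and on the language. We ignore rounding where it has no effect.

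\subsection{Interactive Proofs}
\begin{definition}
A public-coin interactive proof for a language $L$ is a protocol in which the verifier's messages are its coin tosses, and which satisfies the following. If $x\in L$, the honest prover makes the verifier accept with probability at least $2/3$. If $x\notin L$, no prover makes it accept with probability more than $1/3$. The proof is doubly efficient if the honest prover runs in time $\poly(n)$ and the verifier in time $\widetilde O(n)$.
\end{definition}

In a \emph{streaming} interactive proof \cite{CTY} the verifier sees the input once, before the interaction, as a list of the positions $i$ with $x_i=1$ in arbitrary order. Its costs are its space and the total communication.

\subsection{Semi-unbounded Circuits}
Venkateswaran \cite{Ven} showed that $\LOGCFL$ equals logspace-uniform $\SAC^1$. These are circuits of polynomial size and depth $O(\log n)$, with OR gates of unbounded fan-in, AND gates of fan-in two, and negations only at the inputs. The class contains $\NL$.

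Let $F=n^\delta$. We may assume that the circuit has layers $0,\dots,D$ with $D=O(\log n)$, each consisting of $N$ gates, where $n\leq N\leq\poly(n)$. Layer $0$ consists of literals and constants. A gate $g$ in a layer $i\geq1$ computes
\begin{equation}\label{eq:gate}
g=\bigvee_{f\in[F]}\bigl(g_{f,0}\wedge g_{f,1}\bigr),
\end{equation}
where $g_{f,0}$ and $g_{f,1}$ lie in layer $i-1$ and can be found in logarithmic space. To obtain this form, first replace every OR by a tree of fan-in $F$ and constant depth. Then put a copy of every gate in every layer, fed by the copies in the layer below. Input gates copy themselves, the other gates start at $0$, and terms are repeated as needed.

\subsection{Unambiguous Programs}
\begin{definition}
A \emph{program} with space $S$ is a finite set of procedures with read-only access to a string $w$. A call to a procedure receives an argument of $S$ bits and begins by guessing $S$ bits. It then works deterministically in space $S$, possibly making further calls, nested to depth at most $S$. It either returns a value or aborts, and an abort also aborts the caller. A \emph{run} of a call is a terminating execution that does not abort. The program is \emph{unambiguous on $w$} if every call, with every argument, has at most one run.
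\end{definition}

A procedure that needs fewer guessed bits aborts unless the others are zero. One procedure, which has no argument, is the main procedure. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:program}
Fix a program with space $S=n^\sigma$ for a constant $0<\sigma<1$, a length $|w|\leq\poly(n)$, and a bound $T=\poly(n)$. There is a public-coin protocol with $O(1)$ rounds and communication $S^{O(1)}$ such that, whenever the program is unambiguous on $w$:
\begin{enumerate}
\item If the main procedure has a run of at most $T$ steps, a polynomial-time prover who is given this run is accepted with probability $1$.
\item If the main procedure has no run, every prover is accepted with probability at most $1/n$.
\end{enumerate}
The verifier decides from $w$ and the transcript in time $\poly(n)$ and space $S^{O(1)}$. It uses $w$ only through one sum $\sum_i\alpha_iw_i$ in a field with $2^{O(S)}$ elements, where each $\alpha_i$ is computed from its coins within the same time and space.
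\end{lemma}

\section{Our Result}
Fix a circuit of the form (\ref{eq:gate}) and an input $x$. We first give every gate a unique best certificate. We then show how to commit to all the best certificates of a layer, and finally how to check the commitments against each other.

\begin{definition}
A \emph{scored family} with length $m$ and range $W$ assigns to each $v\in[N]$ a nonempty set $Y_v\subseteq\{0,1\}^m$, and to each $y\in Y_v$ a number $\score(v,y)\in\{0,\dots,W\}$. Each $Y_v$ must have exactly one element $y^*_v$ of largest score, called \emph{optimal}. The \emph{histogram} of the family is $H=(H_0,\dots,H_W)$, where $H_e$ is the number of $v$ with $\score(v,y_v^*)=e$.
\end{definition}

\noindent\textbf{Certificates for the gates.}
We need a range $W$ much smaller than $N$. Weights this small may leave ties, so a certificate is allowed to list several tied alternatives and is rewarded for doing so.

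Let $r$ be a constant with $NDF^{1-r}\leq1/n$. Put
\[
h=\left\lfloor\frac{\delta\log n}{\log(4r+2)}\right\rfloor,\qquad B=(2r+1)^h,\qquad \base(i)=h\left\lfloor\frac{i-1}{h}\right\rfloor\quad(1\leq i\leq D).
\]
Note that $2^hB\leq n^\delta$ and $D/h=O(1)$. Choose independent uniformly random functions $\omega_1,\dots,\omega_D:[F]\to[F^2]$.

Let $a$ be a multiple of $h$. We define \emph{$a$-certificates} for the gates in layers $a,\dots,a+h$. In layer $a$, a true gate has one certificate, of weight $0$ and size $1$, and a false gate has none. In a layer $i>a$, a certificate for $g$ consists of a set $E\subseteq[F]$ with $1\leq|E|\leq r$ and, for each $f\in E$, certificates $y_{f,0}$ for $g_{f,0}$ and $y_{f,1}$ for $g_{f,1}$. We require that
\[
\operatorname{weight}(y_{f,0})+\operatorname{weight}(y_{f,1})+\omega_i(f)
\]
be the same for all $f\in E$, and this common value is the weight. The size is $1$ plus the sum of the sizes of the $y_{f,0}$ and $y_{f,1}$. By induction, a gate has a certificate exactly when it is true. Weights are at most $(2^h-1)F^2$ and sizes are at most $B$.

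For $g$ in a layer $i\geq1$, let $Y_g$ consist of the $\base(i)$-certificates for $g$ and a symbol $\bot$. We give $\bot$ the score $0$, and a certificate the score $B\cdot\operatorname{weight}+\operatorname{size}$. Thus certificates are compared by weight first and by size second. Scores are at most $W=n^{4\delta}$, and we fix one encoding of each element of $Y_g$ in $m=n^{2\delta}$ bits.

\begin{lemma}\label{lem:isolate}
With probability at least $1-1/n$ over $\omega_1,\dots,\omega_D$, the sets $Y_g$ of every layer $i\geq 1$ form a scored family, and $g$ is true if and only if $y_g^*\neq\bot$. The following can then be done in time $\poly(n)$ and space $n^{O(\delta)}$:
\begin{enumerate}
\item testing whether $y\in Y_g$ and finding its score, given access to the truth values in layer $\base(i)$;
\item computing $y_g^*$, given access to the optimal elements of layer $i-1$, or to $x$ if $i=1$.
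\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be a true gate in layer $i$, and work with $\base(i)$-certificates. Write $\mu(\cdot)$ for the largest weight of a certificate. Then $\mu(g)$ is the maximum of $\mu(g_{f,0})+\mu(g_{f,1})+\omega_i(f)$ over the true terms $f$. The first two summands do not depend on $\omega_i$. Hence $r+1$ given terms have equal values with probability at most $F^{-2r}$, and more than $r$ terms attain the maximum with probability at most $F^{r+1}F^{-2r}=F^{1-r}$. By the choice of $r$, with probability at least $1-1/n$ this happens at no gate.

A certificate of weight $\mu(g)$ uses only terms that attain the maximum, with certificates of largest weight below them. Among these, the largest in size uses all such terms, and uses the optimal certificates below them. By induction on the layer it is unique. This also describes how to compute it. Finally, a certificate is tested by checking its nodes one by one.
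\end{proof}

\noindent\textbf{Committing to a scored family.}
Now consider any scored family with $m,W=n^{O(\delta)}$ and histogram $H$. Let $\gamma=1/(3NW)$ and $\nu=\lceil\log^2n\rceil$. For a constant $b\geq8$, let $J$ be the least integer with
\begin{equation}\label{eq:J}
b^{J-1}\geq\nu/\gamma .
\end{equation}
Then $b^J=\poly(n)$ and $4^J\leq16(\nu/\gamma)^{2/\log b}$. We fix $b$ so large that $4^J\leq n^\delta$. Define
\[
P=(2b+1)^{12J},\qquad \lambda_J=1+\frac1{4^JW},\qquad \lambda_j=\lambda_{j+1}^4\quad(0\leq j<J),
\]
\[
\Lambda=P\sum_{e=0}^WH_e\lambda_0^e,\qquad \kappa_j=\frac{1-\lambda_j^{-1}}{1-\lambda_j^{-3/4}},\qquad\rho_j=\frac{\Lambda^{1-b}}{\kappa_j}\quad(0\leq j<J).
\]
These are rational numbers with $n^{O(\delta)}$ bits, and they satisfy
\begin{equation}\label{eq:bounds}
2\leq\lambda_j^{4^jW}\leq3,\qquad\lambda_0\geq1+1/W,\qquad1\leq\kappa_j\leq4/3,\qquad PN\leq\Lambda\leq3PN .
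\end{equation}
In particular $\Lambda=\poly(n)$ and $\Lambda^{1/3}\geq N^4$. We also put
\[
t=\lceil4^JW\log(3PN)\rceil,\qquad K=6PN\,(b^J2^m+1)^t,\qquad\varphi=\lceil2\log K\rceil+\nu=n^{O(\delta)} .
\]

The \emph{seed} consists of hash functions $A_j$ and $C_j$ for $0\leq j<J$, chosen independently from pairwise independent families. The function $A_j$ maps $b\nu$ bits to a pair consisting of $\nu$ bits and a number $u\in\{2^{-\nu},2\cdot2^{-\nu},\dots,1\}$. The function $C_j$ maps $b$ labels, defined next, to $\varphi$ bits. The seed has $n^{O(\delta)}$ bits, and its distribution does not depend on $H$.

We define \emph{valid trees} of levels $0,\dots,J$. Each has a \emph{label} consisting of a name, a score and a fingerprint.
\begin{itemize}
\item A valid tree of level $0$ is a leaf $(v,a,y)$ with $v\in[N]$, $a\in[P]$ and $y\in Y_v$. Its name is $(v,a)$ written in $\nu$ bits, its score is $\score(v,y)$, and its fingerprint is $y$.
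\item Take any $b$-tuple of valid trees of level $j$, with scores $s_1,\dots,s_b$. Applying $A_j$ to their names gives a new name and a number $u$. Applying $C_j$ to their labels gives a new fingerprint. The new score is
\begin{equation}\label{eq:score}
s_1+\dots+s_b+\lfloor\log_{\lambda_j}(\rho_j/u)\rfloor .
\end{equation}
The tuple is a valid tree of level $j+1$ if this score is nonnegative.
\end{itemize}
The last term of (\ref{eq:score}) has absolute value $n^{O(\delta)}$. So, given $H$ and the seed, a label can be computed exactly from the labels of the children in time $\poly(n)$ and space $n^{O(\delta)}$.

\begin{lemma}\label{lem:commit}
With probability at least $1-1/n$ over the seed, all of the following hold.
\begin{enumerate}
\item There is a valid tree of level $J$, and one can be found in polynomial time from $y_1^*,\dots,y_N^*$ and their scores.
\item Every valid tree of level $J$ contains, for every $v\in[N]$, a leaf of the form $(v,a,y_v^*)$.
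\item Different valid trees of the same level have different labels.
\end{enumerate}
\end{lemma}
\begin{proof}
The \emph{skeleton} of a tree is obtained by erasing $y$ from every leaf $(v,a,y)$. All names and all numbers $u$ depend only on the skeleton. Hence the score of a tree is the sum of the scores of its leaves, plus a term that depends only on its skeleton.

We follow $N+1$ processes, all with the same parameters and seed. The \emph{full process} uses the given family. \emph{Process $v$} uses the family with $y_v^*$ deleted from $Y_v$. In a process, a skeleton of level $j$ is \emph{alive} if it becomes a valid tree when every leaf is filled with an available certificate of largest score. If this tree has score $s$, the \emph{mass} of the skeleton is $\lambda_j^s\geq1$. Raising scores at the leaves preserves validity, so every valid tree of a process has a skeleton that is alive in it. Let $X_j$ be the total mass of the alive skeletons of level $j$, divided by $\Lambda$.

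In the full process $X_0=1$. Deleting $y_v^*$ either removes $P$ leaves or lowers their scores by at least one. By (\ref{eq:bounds}) this costs mass at least $P/W$. So $X_0\leq1-\gamma$ in process $v$.

We claim that in each process, except with probability $O(J\Lambda^{-1/3})$, the following holds for all $j\leq J$: the alive skeletons of level $j$ have distinct names, each has mass at most $\Lambda^{1/2}$, and
\begin{equation}\label{eq:track}
\bigl|X_j-X_0^{b^j}\bigr|\leq(2b+1)^j\Lambda^{-1/3}\leq\Lambda^{-1/4}.
\end{equation}
The second inequality holds by the choice of $P$. The claim is clear for $j=0$. Fix $A_0,\dots,A_{j-1}$ so that it holds for $j$. Then $X_j^b\leq2$, and there are at most $2\Lambda$ alive skeletons of level $j$.

For a $b$-tuple of them with masses $M_1,\dots,M_b$, put $p=\rho_jM_1\cdots M_b$. Then $1/\poly(n)\leq p\leq\Lambda^{1-b/2}\leq1$, and summing over all tuples gives
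\begin{equation}\label{eq:sum}
\sum p=\Lambda X_j^b/\kappa_j\leq2\Lambda .
\end{equation}
By (\ref{eq:score}) the score of the tuple is $\lfloor\log_{\lambda_j}(p/u)\rfloor$, so it is alive exactly when $u\leq p$. Let $M(u)$ be its mass, with $M(u)=0$ for $u>p$. This function is nonincreasing, and $M(u)\leq(p/u)^{1/4}$ because $\lambda_{j+1}=\lambda_j^{1/4}$. The score equals $s$ on an interval of length $p\lambda_j^{-s}(1-\lambda_j^{-1})$. Therefore
\[
\int_0^1M(u)\,du=\sum_{s\geq0}p\lambda_j^{-s}(1-\lambda_j^{-1})\lambda_j^{s/4}=\kappa_jp,\qquad
\int_0^1M(u)^2\,du\leq\int_0^p\sqrt{p/u}\,du=2p .
\]
For $u$ uniform on our grid, the expectations of $M$ and $M^2$ are at most these integrals, by monotonicity. The expectation of $M$ falls short of its integral by at most
\[
\int_0^{2^{-\nu}}M(u)\,du\leq\tfrac43p^{1/4}2^{-3\nu/4}=p\cdot n^{-\omega(1)}.
\]
Different tuples have different tuples of names, so their values $u$ are pairwise independent. With (\ref{eq:sum}) we get
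\[
\mathbb E[X_{j+1}]=(1-n^{-\omega(1)})X_j^b,\qquad\operatorname{Var}[X_{j+1}]\leq4/\Lambda .
\]
By Chebyshev's inequality, $|X_{j+1}-X_j^b|\leq\Lambda^{-1/3}$ except with probability $O(\Lambda^{-1/3})$. The map $z\mapsto z^b$ has derivative at most $2b$ on $[0,1+\Lambda^{-1/4}]$, so (\ref{eq:track}) follows for $j+1$. A mass above $\Lambda^{1/2}$ requires $u<p/\Lambda^2$, which by (\ref{eq:sum}) occurs for some tuple with probability at most $2/\Lambda$. Two of the $\poly(n)$ tuples receive the same name with probability $n^{-\omega(1)}$. This proves the claim.

\emph{Part 1.} In the full process $X_J\geq1-\Lambda^{-1/4}>0$. The alive skeletons can be listed level by level, trying at most $(2\Lambda)^b=\poly(n)$ tuples each time. A tree of level $J$ has $b^J=\poly(n)$ leaves.

\emph{Part 2.} In process $v$, (\ref{eq:J}) gives $X_0^{b^{J-1}}\leq e^{-\nu}$, so $X_{J-1}\leq2\Lambda^{-1/4}$ by (\ref{eq:track}). By (\ref{eq:sum}) the expected number of alive skeletons of level $J$ is then at most $2^b\Lambda^{1-b/4}\leq2^b/\Lambda$. So there is none, except with probability $2^b/\Lambda$. A valid tree of level $J$ without a leaf $(v,a,y_v^*)$ would be a valid tree of process $v$, and its skeleton would be alive there.

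\emph{Part 3.} An alive skeleton of the full process has mass at most $\Lambda^{1/2}$. By (\ref{eq:bounds}), its score with optimal leaves is at most $t$. Every leaf that is not optimal lowers the score by at least one, so a valid tree has at most $t$ such leaves. Hence each level has at most $2\Lambda(b^J2^m+1)^t\leq K$ valid trees. Which trees are valid does not depend on the functions $C_j$. Labels of level $0$ are distinct by definition. If the labels of level $j$ are distinct, then different valid trees of level $j+1$ give different inputs to $C_j$. Two of them get the same fingerprint with probability at most $K^22^{-\varphi}\leq2^{-\nu}$.

The total failure probability is $O(NJ\Lambda^{-1/3}+N/\Lambda+J2^{-\nu})\leq1/n$.
\end{proof}

\noindent\textbf{Checking the commitments.}
The protocol starts with the verifier sending $\omega_1,\dots,\omega_D$ and an independent seed for each layer $i\geq1$. Call these coins \emph{good} if the conclusion of Lemma~\ref{lem:isolate} holds, and the conclusion of Lemma~\ref{lem:commit} holds for every layer with its true histogram. The coins are good with probability at least $1-(D+1)/n$.

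For each layer $i\geq1$ the prover replies with a histogram $H^i$ and a label $\mathit{root}^i$. The honest prover sends the true histogram and the label of a valid tree of level $J$. Let $w$ consist of $x$ and these two messages.

For $0\leq i\leq D$ we define a program $\mathcal M_i$ on $w$. Its procedures abort on malformed arguments and on layer numbers $l>i$. In layer $l$ they compute labels using $H^l$ and the seed of that layer.
\begin{itemize}
\item $\Opt(l,g)$. If $l=0$, return the truth value of $g$. Otherwise return the result of $\Visit(l,J,\mathit{root}^l,g)$, without its score.
\item $\Visit(l,j,\mathit{label},g)$ for $j\geq1$. Guess $b$ labels of level $j-1$. Abort unless they produce $\mathit{label}$ and its score is nonnegative. Call $\Visit(l,j-1,\cdot,g)$ on each of them. Return the first result of highest score, or ``none'' if all results are ``none''.
\item $\Visit(l,0,\mathit{label},g)$. Read a leaf $(v,a,y)$ from $\mathit{label}$. Abort unless $y\in Y_v$ and the score in $\mathit{label}$ is correct, using $\Opt(\base(l),\cdot)$ for the truth values in layer $\base(l)$. Return $y$ and its score if $v=g$, and ``none'' otherwise.
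\item $\Main$. If $i<D$, use $\Opt(i,\cdot)$ and Lemma~\ref{lem:isolate} to compute the histogram of layer $i+1$, and abort unless it equals $H^{i+1}$. If $i=D$, abort unless $\Opt(D,\cdot)$ shows that the output gate is true.
\end{itemize}
These programs have space $n^{O(\delta)}$, and their calls are nested to depth $O(JD/h)=O(\log n)$.

\begin{lemma}\label{lem:check}
Suppose that the coins are good and that $H^1,\dots,H^i$ are the true histograms. Then $\mathcal M_i$ is unambiguous on $w$, and for $1\leq l\leq i$ every run of $\Opt(l,g)$ returns $y_g^*$. If moreover $\mathit{root}^1,\dots,\mathit{root}^i$ are labels of valid trees of level $J$, then each $\Opt(l,g)$ has a run of $\poly(n)$ steps.
\end{lemma}
\begin{proof}
We use induction on $l$. Since $\base(l)<l$, every call to $\Opt(\base(l),\cdot)$ has at most one run, and such a run gives the correct truth value. It follows that a run of $\Visit(l,j,\mathit{label},g)$ traverses a valid tree of level $j$ with the given label, and that this tree determines the run. By part 3 of Lemma~\ref{lem:commit} there is at most one such tree, and hence at most one run. For $j=J$ the tree contains $y_g^*$ by part 2, so the run returns $y_g^*$. The procedures $\Opt$ and $\Main$ make no guesses of their own.

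If the root labels belong to valid trees, then guessing the labels in these trees gives a run. Each call to $\Opt(l,\cdot)$ takes $\poly(n)$ steps apart from $\poly(n)$ calls to $\Opt(\base(l),\cdot)$. This recursion has depth at most $\lceil D/h\rceil=O(1)$, so the total is $\poly(n)$.
\end{proof}

The parties now run the protocol of Lemma~\ref{lem:program} for $\mathcal M_0,\dots,\mathcal M_D$ in parallel. The statement that all $D+1$ verifiers accept is a deterministic function of $w$ and the transcripts, computable in time $\poly(n)$ and space $n^{O(\delta)}$. The prover proves this statement with the protocol of Fact~\ref{fact:rrr}, run twice.

\medskip
\noindent\textbf{Completeness and soundness.}
Assume that the coins are good. If the circuit accepts $x$, then with the honest reply every $\mathcal M_i$ is unambiguous and has a run of polynomial length, by Lemma~\ref{lem:check}. So the verifier accepts.

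Suppose that the circuit rejects $x$, and fix any reply of the prover. If some histogram is wrong, let $H^{i+1}$ be the first wrong one. Otherwise let $i=D$. In both cases Lemma~\ref{lem:check} shows that $\mathcal M_i$ is unambiguous and that its main procedure has no run. The verifier for $\mathcal M_i$ therefore accepts with probability at most $1/n$. If it rejects, the last step accepts with probability at most $1/4$. The soundness error is thus at most $(D+2)/n+1/4<1/3$.

\medskip
\noindent\textbf{Analysis of rounds, communication and time.}
There are two initial messages, followed by two stages of $O(1)$ rounds each. The total communication is $n^{O(\delta)}$. Before the last stage the verifier only tosses coins and records messages, so its running time is $\widetilde O(n)+n^{O(\delta)}$. The prover computes all optimal certificates by Lemma~\ref{lem:isolate} and the trees by Lemma~\ref{lem:commit}. From these he obtains the runs, all in polynomial time. The constants in $n^{O(\delta)}$ are absolute, so we may take $\delta$ to be a small multiple of $\epsilon$. We have proved the following.

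\begin{theorem}\label{thm:main}
For every language in $\LOGCFL$, and in particular every language in $\NL$, and for every $\epsilon>0$, there is a public-coin interactive proof with $O(1)$ rounds and communication $O(n^\epsilon)$. The honest prover runs in time $\poly(n)$ and the verifier in time $\widetilde O(n)$.
\end{theorem}

\begin{corollary}
For every $\epsilon>0$, every language in $\mathrm{NSPACE}(n)$ has a constant-round public-coin interactive proof with prover time $2^{O(n)}$ and verifier time $O(2^{\epsilon n})$.
\end{corollary}
\begin{proof}
Padding the input to length $2^{\epsilon n/2}$ gives a language in $\NL$.
\end{proof}

\begin{corollary}
For every $\epsilon>0$, every language in $\LOGCFL$ has a streaming interactive proof with $O(1)$ rounds, space and communication $O(n^\epsilon)$, and polynomial time for both parties. This includes reachability in a directed graph given as a stream of distinct edges.
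\end{corollary}
\begin{proof}
Omit the last stage. The verifier tosses all its coins before the stream and reveals them in the prescribed rounds. During the stream it accumulates the contribution of $x$ to each of the $D+1$ sums from Lemma~\ref{lem:program}. It stores the rest of $w$ and the transcripts, and makes the $D+1$ decisions itself.
\end{proof}

\section{Conclusions and Open Problems}
We have shown that $\NL$ and $\LOGCFL$ have doubly-efficient interactive proofs with a constant number of rounds. The proof makes these computations strongly unambiguous in polynomial time and space $n^\epsilon$, with the help of a short random seed and a short message from the prover.

The question remains open for all of $\NC$. The first cases are $\mathrm{AC}^1$ and the determinant. Our argument needs every true gate to have a short certificate relative to a layer $\Omega(\log n)$ steps below it, and we do not know such certificates in either case.

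Our protocol has completeness error $O((\log n)/n)$, and it would be interesting to remove it. We have also made no attempt to optimize the number of rounds or the degree of the prover's running time, both of which are large constants. Finally, Lemma~\ref{lem:commit} allows $2^{n^{O(\delta)}}$ valid trees, far too many to search. It therefore leaves open whether directed reachability can be decided without a prover in polynomial time and space $n^\epsilon$.

\begin{thebibliography}{99}
\bibitem{AR} N.~Amit and G.~N. Rothblum. Constant-round arguments from one-way functions. In \emph{STOC}, 2023.
\bibitem{BBRS} G.~Barnes, J.~F. Buss, W.~L. Ruzzo, and B.~Schieber. A sublinear space, polynomial time algorithm for directed $s$-$t$ connectivity. \emph{SIAM J. Comput.}, 27(5), 1998.
\bibitem{BGHK} B.~Berger, R.~Goyal, M.~M. Hong, and Y.~T. Kalai. Efficiently batching unambiguous interactive proofs. In \emph{FOCS}, 2025.
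\bibitem{BCDRT} A.~Borodin, S.~A. Cook, P.~W. Dymond, W.~L. Ruzzo, and M.~Tompa. Two applications of inductive counting for complementation problems. \emph{SIAM J. Comput.}, 18(3), 1989.
\bibitem{BJLR} G.~Buntrock, B.~Jenner, K.-J. Lange, and P.~Rossmanith. Unambiguity and fewness for logarithmic space. In \emph{FCT}, 1991.
\bibitem{CHKX} L.~Chen, M.~M. Hong, Y.~T. Kalai, and Z.~Xi. Towards a doubly efficient IP = PSPACE. arXiv:2606.21799, 2026.
\bibitem{CTY} G.~Cormode, J.~Thaler, and K.~Yi. Verifying computations with streaming interactive proofs. \emph{Proc. VLDB Endow.}, 5(1), 2011.
\bibitem{GW} A.~G\'al and A.~Wigderson. Boolean complexity classes vs.\ their arithmetic analogs. \emph{Random Struct. Algorithms}, 9, 1996.
\bibitem{GSTV} B.~Garvin, D.~Stolee, R.~Tewari, and N.~V. Vinodchandran. ReachFewL = ReachUL. \emph{Comput. Complexity}, 23, 2014.
\bibitem{GR} O.~Goldreich and G.~N. Rothblum. Constant-round interactive proof systems for AC$^0[2]$ and NC$^1$. In \emph{Computational Complexity and Property Testing}, pages 326--351. Springer, 2020.
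\bibitem{GKR} S.~Goldwasser, Y.~T. Kalai, and G.~N. Rothblum. Delegating computation: interactive proofs for muggles. \emph{J. ACM}, 62(4), 2015.
\bibitem{GS} S.~Goldwasser and M.~Sipser. Private coins versus public coins in interactive proof systems. In \emph{STOC}, 1986.
\bibitem{Imm} N.~Immerman. Nondeterministic space is closed under complementation. \emph{SIAM J. Comput.}, 17(5), 1988.
\bibitem{LFKN} C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM}, 39(4), 1992.
\bibitem{vMP} D.~van Melkebeek and G.~Prakriya. Derandomizing isolation in space-bounded settings. \emph{SIAM J. Comput.}, 48(3), 2019.
\bibitem{RRR} O.~Reingold, G.~N. Rothblum, and R.~D. Rothblum. Constant-round interactive proofs for delegating computation. \emph{SIAM J. Comput.}, 50(3), 2021. Preliminary version in \emph{STOC}, 2016.
\bibitem{RRR18} O.~Reingold, G.~N. Rothblum, and R.~D. Rothblum. Efficient batch verification for UP. In \emph{CCC}, 2018.
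\bibitem{RA} K.~Reinhardt and E.~Allender. Making nondeterminism unambiguous. \emph{SIAM J. Comput.}, 29(4), 2000.
\bibitem{Sze} R.~Szelepcs\'enyi. The method of forced enumeration for nondeterministic automata. \emph{Acta Inform.}, 26, 1988.
\bibitem{Ven} H.~Venkateswaran. Properties that characterize LOGCFL. \emph{J. Comput. Syst. Sci.}, 43(2), 1991.
\bibitem{Wag} D.~Wagner. A generalized birthday problem. In \emph{CRYPTO}, 2002.
\bibitem{WX} R.~Williams and Z.~Xi. Short non-interactive proofs for time-space computations. arXiv:2612.30022, 2026.
\end{thebibliography}

\appendix
\section{The protocol of \cite{RRR} for unambiguous programs}\label{app}
Fact~\ref{fact:rrr} concerns deterministic machines, so Lemma~\ref{lem:program} does not follow from it directly. We give a full proof. The checksums and the restarted conversations are those of \cite{RRR}, and the union bound over small sets of rows follows \cite{RRR18}.

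Fix an explicit field $\KK$ of characteristic two with $2^S\leq|\KK|\leq2^{3S}$, and a constant $\eta>0$ to be chosen later. An \emph{algebraic protocol} has an instance $z$, which is a vector over $\KK$ of length $\poly(n)$, and a constant number $\ell$ of rounds. In round $i$ the prover sends a vector $\mu_i$ over $\KK$, and the verifier replies with coins $\beta_i$. The verifier accepts if $(z,\mu_1,\dots,\mu_\ell)$ satisfies a system of $\poly(n)$ polynomial equations of constant degree. The coefficients may depend on $w$ and on the coins. The \emph{size} of the protocol is the length of the transcript in field elements, and is always $\poly(n)$.

\begin{definition}
An algebraic protocol is \emph{unambiguous for a set $Z$ with error $\epsilon$} if:
\begin{enumerate}
\item Each $z\in Z$ has a deterministic \emph{canonical} strategy that is always accepted.
\item For $z\notin Z$, every prover is accepted with probability at most $\epsilon$.
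\item For $z\in Z$, every round $i$ and all fixed $\beta_1,\dots,\beta_{i-1}$, a prover who first departs from the canonical strategy in round $i$ is accepted with probability at most $\epsilon$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:forms}
Suppose that $Z$ has an unambiguous protocol of size $c$ and error $\epsilon$. Then it has one of size $c+O(n^\eta)$ and error $\epsilon+\poly(n)/|\KK|$ whose equations involve the instance and the messages only through $O(n^\eta)$ linear forms. These forms depend only on the coins.
\end{lemma}
\begin{proof}
Run the given protocol, and let $E_1,E_2,\dots$ be its equations, of degree at most $\Delta$. Let $U=(1,z,\mu_1,\dots,\mu_\ell)$. Pad $U$ with zeros and index it by $I^g$, where $I\subseteq\KK$ has size $n^\eta$ and $g$ is a constant. The verifier sends a random $\theta\in\KK$. We can write
\[
\sum_i\theta^iE_i=\sum_{a_1,\dots,a_\Delta\in I^g}\Gamma(a_1,\dots,a_\Delta)\,U(a_1)\cdots U(a_\Delta)
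\]
for a table of coefficients $\Gamma$. If some equation fails, this sum is nonzero except with probability $\poly(n)/|\KK|$.

Let $\widetilde\Gamma$ and $\widetilde U$ be the extensions of degree less than $|I|$ in each variable. Apply the sum-check protocol \cite{LFKN} to the claim that the sum is zero. It has $g\Delta$ rounds, each with a polynomial of degree less than $2|I|$. Its checks involve only these polynomials and the final value
\[
\widetilde\Gamma(r_1,\dots,r_\Delta)\,\widetilde U(r_1)\cdots\widetilde U(r_\Delta).
\]
Each $\widetilde U(r_i)$ is a constant plus a linear form in the instance and the messages. If the sum is nonzero, or if any polynomial sent is not the correct one, the sum-check accepts with probability $O(n^\eta)/|\KK|$.
\end{proof}

\begin{lemma}\label{lem:batch}
Let $k\leq S$ and $n^{3\eta}\leq\tau\leq S/2$. If $Z$ has an unambiguous protocol of size $c$ and error $2^{-\tau}$, then $Z^k$ has one of size $O(\tau(c+n^\eta)+Sn^\eta)$ and error $2^{-\tau/n^{3\eta}}$.
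\end{lemma}
\begin{proof}
Let $d=\lceil\tau/n^\eta\rceil$. If $k\leq d$, run the protocol on all instances in parallel with the same coins. Otherwise we reduce the number of instances by a factor $n^\eta$, as follows.

Apply Lemma~\ref{lem:forms}. Call the resulting protocol $\Pi$, and its error $\epsilon=O(2^{-\tau})$. Let $Q_\beta$ be its list of linear forms for the coins $\beta$. Let $G$ be a $d\times k$ Vandermonde matrix, so that any $d$ columns of $G$ are independent. The instances $z_1,\dots,z_k$ are the rows of a matrix $\mathbf z$.

The parties simulate $\Pi$ on all instances with the same coins. In round $i$, the canonical prover forms the matrix whose rows are the $k$ canonical messages, and sends only its product $\chi_i$ with $G$. After the last coins he sends a matrix $\mathbf t$, whose row $t_j$ is the value of $Q_\beta$ on $z_j$ and its canonical messages. The verifier checks that every $t_j$ satisfies the equations of $\Pi$, and that
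\begin{equation}\label{eq:checksum}
G\mathbf t=Q_\beta(G\mathbf z,\chi_1,\dots,\chi_\ell),
\end{equation}
where $Q_\beta$ is applied to each row. Define
\[
Z_\beta=\{(z,t):z\in Z\text{ and }t=Q_\beta(z,\text{the canonical messages for $z$ against }\beta)\}.
\]
If all $z_j$ lie in $Z$ and the prover is canonical, the checks pass and all pairs $(z_j,t_j)$ lie in $Z_\beta$.

Suppose instead that some $z_j\notin Z$, or that the prover departs from the canonical strategy after some fixed history. We claim that, except with probability $k^d\epsilon$, either a check fails or more than $d$ pairs lie outside $Z_\beta$.

If all $z_j\in Z$ and the first departure is in $\mathbf t$, then by (\ref{eq:checksum}) the change in $\mathbf t$ is annihilated by $G$. So it affects more than $d$ rows.

In the other cases, fix a set $V$ of $d$ indices such that $z_j\in Z$ for all $j\notin V$. Give the rows outside $V$ their canonical messages. In each round $i$ there is then exactly one choice of messages for the rows in $V$ that agrees with $\chi_i$, and it is determined before $\beta_i$ is sent. This defines a strategy in $\Pi$ for each $j\in V$. Suppose that the checks pass and that all pairs outside $V$ lie in $Z_\beta$. Then (\ref{eq:checksum}) forces $t_j$, for $j\in V$, to be the value of $Q_\beta$ on the conversation just defined. So all these conversations are accepted by $\Pi$. But either one of them has an instance outside $Z$, or one of them first departs from the canonical strategy in the same round as our prover. That conversation is accepted with probability at most $\epsilon$. A union bound over $V$ proves the claim.

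The verifier now picks $\lceil k/n^\eta\rceil$ indices independently at random and keeps only those pairs. If more than $d$ pairs are outside $Z_\beta$, it misses all of them with probability at most $e^{-d/n^\eta}$.

To continue we need an unambiguous protocol for $Z_\beta$. On instance $(z,t)$ the prover sends all his messages $\mu_1,\dots,\mu_\ell$ against $\beta$, and the verifier checks that $t=Q_\beta(z,\mu_1,\dots,\mu_\ell)$. Then, for each $i\leq\ell$, the parties restart $\Pi$ from the history $\mu_1,\beta_1,\dots,\beta_{i-1},\mu_i$ with fresh coins, and the verifier requires acceptance every time. If $z\notin Z$, the first restart rejects with probability at least $1-\epsilon$. If $\mu_i$ is the first message that is not canonical, then restart $i$ does. A later departure is caught in the restart in which it occurs. So this protocol is unambiguous with error $\epsilon$, and it is larger than $\Pi$ by a constant factor.

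After $O(1)$ such reductions at most $d$ instances remain. Each reduction contributes $O(d(c+n^\eta)+kn^\eta)$ to the size. Since $k^d=2^{o(\tau)}$, the total error is $O(k^d2^{-\tau}+e^{-\tau/n^{2\eta}})\leq2^{-\tau/n^{3\eta}}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:program}]
Choose a constant $R\geq1$ with $S^R\geq2T$. A \emph{configuration} consists of a clock in $\{0,\dots,S^R\}$ and a stack of frames, and has $O(S^2)$ bits. A frame holds a procedure name, its argument, its guess, its local state, and the time at which it was pushed. One step advances the clock and does one of three things: it pushes a frame with an arbitrary guess, it pops a frame and returns its value, or it makes a deterministic move in the top frame. Aborting and malformed configurations have no successor. The bottom frame calls the main procedure, discards its result and then idles. So we have to verify that two fixed configurations are joined by a path of length $S^R$.

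If the program is unambiguous on $w$, any two configurations are joined by at most one path. Indeed, two different paths must first differ at a push, say at time $t_0$ and depth $e$, where the same call makes two different guesses. Suppose that the final configuration has a frame at depth $e$ with time $t_0$. On both paths this is the frame pushed at time $t_0$, so the guesses are equal, a contradiction. Otherwise both paths have popped that frame, and the call has two different runs, again a contradiction.

Let $Z_j$ be the set of pairs of configurations joined by a path of length $S^j$. Membership in $Z_0$ is decided by a circuit of size $S^{O(1)}$, given the bit of $w$ under the input head. Write the position of the head with $g=O(1)$ digits in base $S$, and let the circuit also compute the indicator vectors $e_1,\dots,e_g\in\{0,1\}^S$ of these digits. The bit being read is
\begin{equation}\label{eq:lookup}
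\sum_{a_1,\dots,a_g}w_{a_1\dots a_g}\,e_1(a_1)\cdots e_g(a_g).
\end{equation}
In the protocol for $Z_0$ the prover sends this bit and the values of all gates. The equations say that the instance is Boolean, that the bit equals (\ref{eq:lookup}), that every gate is correct, and that the output is $1$. They have one solution for an instance in $Z_0$ and none otherwise. This is an unambiguous protocol of size $S^{O(1)}$ and error $0$.

In the protocol for $Z_{j+1}$ the prover sends the $S-1$ intermediate configurations at distance $S^j$ from one another. The parties then apply Lemma~\ref{lem:batch} to the resulting $S$ instances of $Z_j$. Since paths are unique, any first message other than the canonical one produces an instance outside $Z_j$. So this protocol is unambiguous as well.

Take $\eta=\sigma/(3(R+1)^2)$ and $\tau_j=n^{3\eta(R+1-j)}$. By induction the protocol for $Z_j$ has error at most $2^{-\tau_j}$. Its size $c_j$ satisfies $c_{j+1}=O(\tau_0c_j)+S^{O(1)}$, and $\tau_0^R\leq S$. So $c_R=S^{O(1)}$. We finish with one more application of Lemma~\ref{lem:forms}, after which the error is still below $1/n$.

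Each canonical strategy makes polynomially many calls to the strategies it is built from, and the construction has constant depth. In an honest execution all these calls concern subpaths of the given run. So the prover runs in polynomial time.

Each coefficient of a new equation is a sum of $\poly(n)$ terms, computed from earlier coefficients and the coins. As there are $O(1)$ stages, the verifier can recompute any coefficient, and evaluate all equations, in time $\poly(n)$ and space $S^{O(1)}$. Finally, $w$ enters only through (\ref{eq:lookup}). We have only copied equations, substituted variables and taken linear combinations, so every coefficient is an affine function of the bits of $w$. After the last application of Lemma~\ref{lem:forms}, the verifier depends on $w$ only through the single value $\widetilde\Gamma(r_1,\dots,r_\Delta)=\alpha_0+\sum_i\alpha_iw_i$. The numbers $\alpha_i$ are obtained by evaluating this expression at $w=0$ and at the unit vectors.
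\end{proof}

\end{document}
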